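\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\na\nabla
\let\eps\varepsilon
\newcommand{\N}{{\mathbb N}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\QQ}{{\mathcal Q}}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sV}{{\mathsf V}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Nematic flows with variable degree of orientation]{Ericksen's nematic
flows with variable degree of orientation: regularity, compactness, existence}
\author{Claude}
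\date{Autonomous unpublished manuscript}


\begin{abstract}
Ericksen's equations for the flow of a nematic liquid crystal with variable
degree of orientation are analyzed in bounded three-dimensional domains. They
couple the Navier--Stokes equations to a director equation that degenerates on
the defects. Global weak solutions satisfying the energy inequality are shown to
exist for arbitrary data of finite energy. The result holds for the one-constant
elastic energy with any ratio of its two moduli, a singular bulk potential, and
the full viscous stress. No smallness, symmetry, or range condition is imposed,
and no defect measure appears. For almost every time, the order parameter is
H\"older continuous in the interior, also across the defects. The proof rests on
a quantitative strong convergence result for the gradients of maps into a cone,
which is uniform in the time step of the approximation.
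\end{abstract}

\maketitle


\section{Introduction}

A nematic liquid crystal is a fluid of rod-like molecules which tend to align.
The Ericksen--Leslie theory describes the local axis of alignment by a unit
vector $n$, the director. It assigns infinite energy to the disclination lines
that are seen in experiments. For this reason, Ericksen \cite{Eri91} added a
scalar unknown $s\in J:=(-\frac12,1)$, the degree of orientation, and replaced
the elastic energy density, in its simplest form, by
$$
  \frac{\kappa}{2}|\na s|^2+\frac{s^2}{2}|\na n|^2+\psi(s),\quad \kappa>0.
$$
The bulk potential $\psi$ confines $s$ to $J$. Defects are the zeros of $s$.
There the fluid is isotropic, and $n$ may be discontinuous at finite cost.

The dynamic equations of \cite{Eri91} for the velocity $v$, the pressure $p$,
and the pair $(s,n)$ read as
\begin{align}
  &\pa_t v+v\cdot\na v+\na p
  =\diver\big(\sigma-\kappa\na s\otimes\na s-s^2\na n^\top\na n\big),
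  \quad\diver v=0, \label{1.v}\\
  &\beta_2\dot s+\beta_1 n\cdot An=\kappa\Delta s-s|\na n|^2-\psi'(s),
  \label{1.s}\\
  &n\times(\gamma_1N+\gamma_2An)=\diver(s^2n\times\na n),\quad |n|=1.
  \label{1.n}
\end{align}
The dot denotes $\pa_t+v\cdot\na$. We write $Dv$ and $Sv$ for the symmetric and
skew parts of $\na v=(\pa_jv_i)$, and we set $A=Dv$ and $N=\dot n-(Sv)n$. The
viscous stress is
\begin{equation}\label{1.sigma}
  \sigma=(\beta_1\dot s+\alpha_1n\cdot An)n\otimes n+\alpha_2N\otimes n
  +\alpha_3n\otimes N+\alpha_4A+\alpha_5An\otimes n+\alpha_6n\otimes An,
\end{equation}
and all the coefficients depend on $s$. The equations are posed in a bounded
domain $\Omega\subset\R^3$ with no-slip and strong anchoring conditions,
\begin{equation}\label{1.bc}
  (v,s,n)=(v^0,s^0,n^0)\ \mbox{at }t=0,\qquad
  (v,s,n)=(0,s^0,n^0)\ \mbox{on }\pa\Omega.
\end{equation}

The energy bounds $s\na n$ in $L^2$, but it gives no control of $\na n$ itself.
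Moreover, both \eqref{1.v} and \eqref{1.s} contain terms that are quadratic in
the gradients and only integrable. To the best of our knowledge, the existence
of global weak solutions to \eqref{1.v}--\eqref{1.bc} has been open since the
model was proposed. We prove it in this paper. Our results are as follows.

\subsection*{Reformulation and energy structure}

The pair $(s,n)$ is encoded in a single variable $z$, which takes values in a
cone $\CC\subset\R^m$ and satisfies $|\na z|^2=\kappa|\na s|^2+s^2|\na n|^2$.
The vertex of $\CC$ is the isotropic state. The use of cones goes back to the
static theory \cite{Lin91}. We choose the embedding in such a way that $s$ and
$s\,n\otimes n$ are linear functions of $z$. As a consequence, the part of the
viscous stress that survives at $s=0$ is linear in the rates of $z$ and $v$,
and it is stable under weak convergence; see Lemma \ref{lem.diss}. Oriented
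directors and line fields are treated at the same time.

\subsection*{Analysis of the flow equations}

Our main result is Theorem \ref{thm.ex}. It provides a global weak solution for
every $\kappa>0$ and all data of finite energy. The solution satisfies the
energy inequality with the full dissipation, and $z(t)$ is locally H\"older
continuous for almost every $t$.

Let us describe what was known. Minimizers of the static energy exist
\cite{Amb90,Lin91} and are H\"older continuous \cite{Lin91}, and their defect
sets are studied in \cite{AHL17,HaLi93}. For the evolution, a special case of
Ericksen's equations without flow was analyzed by Calderer, Golovaty, Lin, and
Liu \cite{CGLL02}. Barrett, Feng, and Prohl \cite{BFP06} proved global existence
for a modification of that system. Plane Poiseuille flows are discussed in
\cite{CaLi00}.

More is available for neighboring models. If the constraint $|n|=1$ is replaced
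by a penalty \cite{LiLi95}, or if an unconstrained tensor is used \cite{PaZa11},
then the equation for the order parameter is semilinear, and the dissipation
controls its second derivatives. No such estimate comes with
\eqref{1.s}--\eqref{1.n}. For the simplified Ericksen--Leslie system, in which
$s$ is constant, global weak solutions were constructed in two dimensions in
\cite{LLW10}. The work closest to ours is that of Lin and Wang \cite{LiWa16} in
three dimensions. They prove the strong convergence of the director gradients
on almost every time slice, provided that the initial director lies in a
hemisphere. This condition is also imposed in the recent work \cite{BrNg26},
while axial symmetry is assumed in \cite{KoWa24}. We also argue on time slices.
However, our target is singular, we need no condition on the range, and we
allow for the full stress \eqref{1.sigma}.

Our starting point is an idea of Braukhoff and J\"ungel \cite{BrJu18}. They
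studied a time-discrete version of the energy-transport system
$$
  \pa_t\rho=\diver\bigg(\frac{W\na\rho}{g(\rho)}\bigg),\quad
  \pa_tW=c\diver\bigg(\frac{\na W}{g(\rho)}\bigg)-U\frac{W|\na\rho|^2}{g(\rho)}
$$
for atoms in an optical lattice. As in \eqref{1.s}--\eqref{1.n}, one unknown is
the degenerate diffusion coefficient of the other one and is depleted by the
weighted squared gradient. They obtain the strong convergence of the weighted
gradients by testing with the difference between the approximation and its
limit, multiplied by the degenerate coefficient. The equation for the
coefficient is then formulated with test functions that carry the same weight.
We use both devices, in Proposition \ref{prop.conv} and in \eqref{ex.z}.

Two further ingredients are needed here. First, the constraint $|n|=1$ produces
a term of critical growth in the director equation. Thus the weighted test
function is useful only if the difference is \emph{uniformly} small. We prove a
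H\"older estimate that depends only on the $L^2$ norms of $z$ and of the force
acting on it; see Proposition \ref{prop.hol}. It does not follow from the theory
of minimizers, since a time-discrete solution is almost minimizing only on
scales that shrink with the time step. Second, the coupling terms in the
dissipation leave no room for the loss of a factor $1/2$ that occurs in the
usual estimate for minimizing movements. We avoid this loss by an adaptive
choice of the time step; see Lemma \ref{lem.step}.

\bigskip\noindent
Section \ref{sec.ref} contains the assumptions and the reformulation. The
H\"older estimate is proved in Section \ref{sec.hol}, and the convergence of the
gradients is derived from it in Section \ref{sec.conv}. Section \ref{sec.ex}
presents the existence theorem and its proof. The algebra of the viscous stress
is carried out in the Appendix.


\section{Reformulation and energy structure}\label{sec.ref}

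\subsection{Assumptions}

We impose the following conditions.
\begin{itemize}
\item[(H1)] The potential $\psi\in C^2(J)$ is nonnegative. It is convex near
both endpoints of $J$ and tends to infinity there.
\item[(H2)] The coefficients $\alpha_i$, $\beta_i$ are continuous on
$\overline J$, and there exist $g_1$, $g_2\in C(\overline J)$ such that
\begin{align*}
  &\gamma_1=\alpha_3-\alpha_2=s^2g_1,\quad
  \gamma_2=\alpha_6-\alpha_5=\alpha_2+\alpha_3=sg_2,\\
  &\alpha_1(0)=0,\quad\alpha_5(0)+\alpha_6(0)=0,\quad g_2(0)=2\beta_1(0).
\end{align*}
\item[(H3)] There exists $c>0$ such that, for all $s\in\overline J$,
$n\in\Sph^2$, $a\in\R$, $b\perp n$, and all symmetric trace-free matrices $A$,
\begin{align}
  \beta_2a^2&+g_1|b|^2+2\beta_1a\,n\cdot An+2g_2b\cdot An
  +\alpha_1(n\cdot An)^2 \label{2.diss}\\
  &+\alpha_4|A|^2+(\alpha_5+\alpha_6)|An|^2\ge c\big(a^2+|b|^2+|A|^2\big).
  \nonumber
\end{align}
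\end{itemize}
For $a=\dot s$ and $b=sN$, the left-hand side of \eqref{2.diss} is the
dissipation density. The identity $\gamma_2=\alpha_2+\alpha_3$ is Parodi's
relation. The conditions at $s=0$ mean that, as $s\to0$, the stress depends on
the director only through the corotational derivative $\mathring Q$ of the tensor
$Q=s(n\otimes n-\frac13{\mathbb I})$. Flow-induced ordering, i.e.\
$\beta_1(0)\ne0$, is allowed. For instance, (H2)--(H3) hold for the dissipation
$k_1|\mathring Q|^2+2k_2\mathring Q:A+k_3|A|^2$ with $k_1>0$ and $k_2^2<k_1k_3$.
We extend $\alpha_i$, $\beta_i$, $g_i$ continuously by constants to $\R$, and we
set $\psi=\infty$ outside $J$.

\subsection{The cone of states}

Fix $\ell\in\N$ with $\kappa(\ell+2)>2$. Let $c_1$, $c_2>0$ be given by
$c_2^2=1/(\ell+2)$ and $c_1^2=\kappa-2c_2^2$, and define
$$
  e(n)=\big(c_1,\ c_2\,n\otimes n,\ c_2\,n^{\otimes\ell}\big)\in\R^m,\qquad
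  \CC=\{z=s\,e(n):\ s\in\R,\ n\in\Sph^2\}.
$$
Then $\CC$ is the cone over a compact smooth submanifold of the unit sphere, and
$s$ and $s\,n\otimes n$ are restrictions of linear functions of $z\in\R^m$. If
$\ell$ is odd, a point $z\neq0$ determines $(s,n)$. If $\ell$ is even, it
determines $(s,\pm n)$, and $n$ is a line field. Correspondingly, $z$ is a
bi-Lipschitz function of $(s,sn)$ or of $Q$, because these correspondences are
one-homogeneous diffeomorphisms away from the vertex. So $z\in H^1$ describes
the usual energy class in both cases.

The tangent vectors to $\CC$ at $z=se(n)\neq0$ are
\begin{equation}\label{2.tan}
  q=a\,e(n)+de(n)b,\quad a\in\R,\ b\perp n,\qquad\mbox{and}\quad
  |q|^2=\kappa a^2+|b|^2.
\end{equation}
A derivative $\pa z$ has the coordinates $(a,b)=(\pa s,s\,\pa n)$. For Sobolev
maps, this defines $s\,\pa n$ on $\{z\ne0\}$, while $\pa z=0$ a.e.\ on
$\{z=0\}$. In particular,
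$\na z^\top\na z=\kappa\na s\otimes\na s+s^2\na n^\top\na n$.

The rotations of $\R^3$ act linearly and isometrically on $\R^m$ and preserve
$\CC$. We denote the infinitesimal action of a skew matrix $S$ by $S\star z$.
It has the coordinates $(0,s\,Sn)$. Hence, the corotational derivative
$$
  \mathring z=\pa_tz+v\cdot\na z-Sv\star z
$$
has the coordinates $(\dot s,sN)$. We write $\Psi(z)=\psi(s)$, where $s$ is
understood as a linear function on $\R^m$.

\subsection{Energy and dissipation}

The energy of the system is
$$
  \EE(v,z)=\int_\Omega\Big(\frac12|v|^2+\frac12|\na z|^2+\psi(s)\Big)dx.
$$
Difference quotients of $z$ are not tangent to $\CC$. We therefore extend the
dissipation to all vectors of $\R^m$. The proof of the next lemma is given in
the Appendix.

\begin{lemma}[Dissipation]\label{lem.diss}
There are bounded Borel families of linear maps $\sM(z)$, $\sB(z)$, $\sV(z)$,
$z\in\CC$, with $\sM$ and $\sV$ symmetric, having the following properties.
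\begin{itemize}
\item[\rm(i)] $\sB$ and $\sV$ are continuous on $\CC$, and $\sM$ is continuous
on $\CC\setminus\{0\}$.
\item[\rm(ii)] For some $c>0$, all $q\in\R^m$, and all symmetric trace-free $A$,
$$
  \DD(z;q,A):=\sM(z)q\cdot q+2\sB(z)q:A+\sV(z)A:A\ge c(|q|^2+|A|^2).
$$
If $q$ has the form \eqref{2.tan}, then $\DD$ equals the left-hand side of
\eqref{2.diss}.
\item[\rm(iii)] If $s\in J$, the viscous force
$F:=\sM(z)\mathring z+\sB(z)^*Dv$ satisfies, for all skew $S$ and all vector
fields $w$,
\begin{align}
  &F\cdot z=s(\beta_2\dot s+\beta_1n\cdot An),\quad
  F\cdot(S\star z)=(\gamma_1N+\gamma_2An)\cdot Sn, \label{2.F}\\
  &\sigma:\na w=\big(\sB(z)\mathring z+\sV(z)Dv\big):Dw-F\cdot(Sw\star z).
  \label{2.sigma}
\end{align}
\end{itemize}
\end{lemma}

With this notation, \eqref{1.s}--\eqref{1.n} say that $\Delta z-F-\na\Psi(z)$ is
normal to $\CC$. Smooth solutions satisfy
$d\EE/dt=-\int_\Omega\DD(z;\mathring z,Dv)dx$. Thus the energy identity bounds
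the force $F$ in $L^2$.


\section{A H\"older estimate for maps into cones}\label{sec.hol}

In this and the next section, $\CC\subset\R^m$ may be the cone over any compact
smooth submanifold, without boundary, of the unit sphere. Constants $C$ depend
only on $\CC$.

Let $U\subset\R^3$ be open and bounded. Let $G(x,\xi)$ be measurable in $x\in U$
and of class $C^1$ in $\xi\in\R^m$, with $G(\cdot,0)\in L^1(U)$ and
$|\na_\xi G(x,\xi)|\le g_0(x)+c_0|\xi|$ for some $g_0\in L^2(U)$, $c_0\ge0$. We
say that $z\in H^1(U;\CC)$ is a \emph{minimizer with force $f$} if, for some
such $G$, it minimizes
$$
  \int_U\Big(\frac12|\na z|^2+G(x,z)\Big)dx
$$
with respect to compactly supported perturbations in $H^1(U;\CC)$, and
$f=\na_\xi G(\cdot,z)$. This class is invariant under dilations in $x$ and under
$(z,f)\mapsto(kz,kf)$ for $k>0$.

\begin{proposition}[H\"older estimate]\label{prop.hol}
There exist $\nu\in(0,1)$ and $C>0$, depending only on $\CC$, such that every
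minimizer $z$ with force $f$ in the ball $B_4$ satisfies
$$
  \|z\|_{C^\nu(\overline{B_1})}+\|\na z\|_{L^2(B_1)}
  \le C\big(\|z\|_{L^2(B_4)}+\|f\|_{L^2(B_4)}\big).
$$
\end{proposition}

The point is that $C$ does not depend on $G$. In our application, $c_0$ is of
the order of the inverse time step. The minimizing property enters only through
the Euler--Lagrange equations and through a qualitative continuity statement.
By homogeneity, we assume for the rest of this section that
$\|z\|_{L^2(B_4)}+\|f\|_{L^2(B_4)}\le1$.

\subsection{Variations and first bounds}

The nearest-point projection onto $\CC$ is smooth and one-homogeneous in a
conical neighborhood of $\CC\setminus\{0\}$. We multiply it by a
zero-homogeneous cutoff function that equals one in a smaller such neighborhood.
This gives a Lipschitz retraction $\PP:\R^m\to\CC$, which is smooth outside the
origin. Its derivative is zero-homogeneous, and on $\CC\setminus\{0\}$ it is the
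orthogonal projection onto the tangent space. Therefore, in the operator norm,
\begin{equation}\label{3.P}
  \|D\PP(\xi)\|^2\le1+C\frac{\dist(\xi,\CC)}{|\xi|}\quad\mbox{for }\xi\ne0.
\end{equation}

The variations $(1+t\chi)z$ and $z(x+tw(x))$ give
\begin{align}
  &\int\big(\na z:\na(\chi z)+\chi f\cdot z\big)dx=0, \label{3.rad}\\
  &\int\Big(\frac12|\na z|^2\diver w-\na z^\top\na z:\na w\Big)dx
  =\int f\cdot(w\cdot\na z)dx \label{3.inn}
\end{align}
for compactly supported $\chi\in H^1\cap L^\infty$ with $|z||\na\chi|\in L^2$
and for $w\in C_c^\infty$. In an open set where $z$ is continuous and nonzero,
the variation $\PP(z+t\varphi)$ yields the usual harmonic map equation. Since
$|D^2\PP(\xi)|\le C/|\xi|$, it implies that
\begin{equation}\label{3.harm}
  \bigg|\int\na z:\na\varphi\,dx\bigg|
  \le\int\bigg(C\frac{|\na z|^2}{|z|}+|f|\bigg)|\varphi|dx
\end{equation}
for all $\varphi\in H^1\cap L^\infty$ with compact support in that set.

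We introduce the quantities
$$
  \theta(y,r)=\frac1r\int_{B_r(y)}|\na z|^2dx,\qquad
  H(y,r)=\frac1{r^2}\int_{\pa B_r(y)}|z|^2dS,
$$
which are locally absolutely continuous in $r>0$. Take
$\chi=\phi(|z|^2+\delta^2)^{-1/2}$ with $\phi\ge0$ in \eqref{3.rad} and let
$\delta\to0$. As $|\na|z||\le|\na z|$, we find that $\Delta|z|\ge-|f|$ weakly.
The local maximum principle \cite[Theorem 8.17]{GiTr01} bounds such a
subsolution in $B_3$ by $C(\|z\|_{L^2(B_4)}+\|f\|_{L^2(B_4)})$. We then choose
$\chi=\phi^2$ in \eqref{3.rad}, with a cutoff function $\phi$ on $B_{2r}(y)$, and
obtain
\begin{equation}\label{3.bd}
  |z|\le C\ \mbox{ in }B_3,\qquad
  \theta(y,r)+H(y,r)\le C\ \mbox{ for }y\in B_2,\ r\le\tfrac12.
\end{equation}
Finally, let $\bar z$ be the mean of $z$ over $B_r(y)$. The Poincar\'e, Sobolev,
and trace inequalities show that
\begin{equation}\label{3.poi}
  \dist(\bar z,\CC)+\frac1r\|z-\bar z\|_{L^3(B_r(y))}
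  +\big|H(x,\rho)^{1/2}-\sqrt{4\pi}|\bar z|\big|\le C\theta(y,r)^{1/2}
\end{equation}
whenever $B_\rho(x)\subset B_r(y)$ and $\rho\ge r/2$.

\subsection{A monotonicity formula}

The ratio $\theta/H$ is Almgren's frequency, which was used for Ericksen's
minimizers in \cite{Lin91}. In the presence of a force, it is more convenient to
work with a formula of the type introduced by Weiss \cite{Wei99}, with a free
exponent as in \cite{GaPe09}.

\begin{lemma}[Monotonicity]\label{lem.mono}
Let $y\in B_2$. Then, for a.e.\ $r\le\frac12$,
\begin{equation}\label{3.H}
  |r\pa_rH(y,r)-2\theta(y,r)|\le Cr^{1/2}.
\end{equation}
Moreover, there exists $C_1>0$ such that, for all $0<\mu\le\frac18$ and
$0<r\le R\le\frac12$,
\begin{equation}\label{3.W}
  \frac{\theta(y,r)-\mu H(y,r)}{r^{2\mu}}
  \le\frac{\theta(y,R)-\mu H(y,R)+C_1R^{1/2}}{R^{2\mu}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $y=0$. We approximate $\chi=1_{B_r}$ in \eqref{3.rad} and $w=x1_{B_r}$ in
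\eqref{3.inn}. For a.e.\ $r$, this gives
\begin{align*}
  rH'&=\frac2r\int_{\pa B_r}z\cdot\pa_rz\,dS
  =2\theta+\frac2r\int_{B_r}f\cdot z\,dx,\\
  r\theta'&=2\int_{\pa B_r}|\pa_rz|^2dS-\frac2r\int_{B_r}f\cdot(x\cdot\na z)dx.
\end{align*}
By \eqref{3.bd}, both terms containing $f$ are $O(r^{1/2})$. This proves
\eqref{3.H}. Furthermore,
\begin{align*}
  r^{1+2\mu}\frac{d}{dr}\frac{\theta-\mu H}{r^{2\mu}}
  &=r\theta'-2\mu rH'+2\mu^2H+O(r^{1/2})\\
  &=2\int_{\pa B_r}\Big|\pa_rz-\frac{\mu}{r}z\Big|^2dS+O(r^{1/2}).
\end{align*}
We drop the square and integrate, using $\frac12-2\mu\ge\frac14$.
\end{proof}

\subsection{Regularity where the frequency is small}

We first recall Campanato's iteration. Fix $\lambda\in(0,\frac12)$ and $\eta>0$
with $16\lambda^2+2\eta/\lambda\le\lambda^{2/3}$. Suppose that, for every
$r\le R$, there exists $\rho\in[r/2,r]$ such that the harmonic extension $h$ of
$z|_{\pa B_\rho(y)}$ satisfies
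\begin{equation}\label{3.close}
  \int_{B_\rho(y)}|\na(z-h)|^2dx\le\eta\,r\theta(y,r)+Er^2.
\end{equation}
The function $|\na h|^2$ is subharmonic, and its integral over $B_\rho(y)$ is at
most $r\theta(y,r)$. Hence
$\theta(y,\lambda r)\le\lambda^{2/3}\theta(y,r)+2Er/\lambda$, and by iteration,
\begin{equation}\label{3.camp}
  \theta(y,r)\le C(r/R)^{2/3}\big(\theta(y,R)+ER\big)\quad\mbox{for }r\le R.
\end{equation}
We also use Morrey's lemma \cite[Theorem 7.19]{GiTr01}: a bound
$\theta(y,r)\le K^2r^{2a}$ for all centers and small radii implies a local
$C^a$ seminorm of order $K$.

\begin{lemma}[Small frequency]\label{lem.reg}
There exists $\mu\in(0,\frac18]$, depending only on $\CC$, with the following
property. Let $R\le\frac14$, $B_{2R}(y_0)\subset B_2$, and assume that
\begin{equation}\label{3.small}
  \theta(y,r)+r^{1/2}\le\mu H(y,r)\quad\mbox{for all }y\in B_{2R}(y_0),\ r\le R.
\end{equation}
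Then $\theta(y_0,r)\le C(r/R)^{2/3}(\theta(y_0,R)+R)$ for all $r\le R$.
\end{lemma}

\begin{proof}
{\em Step 1: $z$ is continuous and nonzero in $B_{2R}(y_0)$.}
We compare $z$ with a projected harmonic function, as is customary for
minimizing maps \cite{ScUh82}. Fix $y\in B_{2R}(y_0)$ and $r\le R$, and write
$\theta=\theta(y,r)$. If $\mu$ is small, \eqref{3.poi} and \eqref{3.small} imply
that $\bar z\ne0$ and $\theta\le C\mu|\bar z|^2$. Choose $\rho\in(r/2,r)$ such
that $z\in H^1(\pa B_\rho(y))$ and $\int_{\pa B_\rho(y)}|\na z|^2dS\le2\theta$,
and let $h$ be the harmonic extension. Harmonic extension maps $H^1$ of a sphere
to $H^{3/2}\subset W^{1,3}$ of the ball. Thus, with norms over $B_\rho(y)$,
$$
  \|\na h\|_{L^3}^2\le C\theta,\qquad\|h-\bar z\|_{L^3}\le Cr\theta^{1/2}.
$$
Distinguishing the cases $|h|\ge|\bar z|/2$ and $|h|<|\bar z|/2$, we see that
$$
  \frac{\dist(h,\CC)}{|h|}\le2\,\frac{|h-\bar z|+\dist(\bar z,\CC)}{|\bar z|}.
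$$
The right-hand side has $L^3$ norm at most $C\sqrt\mu\,r$. So \eqref{3.P} and
H\"older's inequality give
$$
  \int_{B_\rho(y)}|\na\PP(h)|^2dx
  \le\int_{B_\rho(y)}|\na h|^2dx+C\sqrt\mu\,r\theta.
$$
The map $\PP(h)$ is a competitor for $z$. Both maps are bounded, and
$|z-\PP(h)|\le C|z-h|$. Minimality and Poincar\'e's inequality yield
$$
  \|\na(z-h)\|_{L^2}^2=\|\na z\|_{L^2}^2-\|\na h\|_{L^2}^2
  \le C\sqrt\mu\,r\theta+C_G\,r\|\na(z-h)\|_{L^2},
$$
where $C_G$ depends on $g_0$ and $c_0$. For small $\mu$, this is \eqref{3.close}
with $E=C_G^2$. By \eqref{3.camp} and Morrey's lemma,
$z\in C^{1/3}_{\rm loc}(B_{2R}(y_0))$. If $z(y)=0$, then $H(y,r)=O(r^{2/3})$,
which contradicts \eqref{3.small}. The constant $C_G$ will not be used again.

{\em Step 2: Improvement of the oscillation.}
Let $\delta\in(0,\frac12]$. We call a ball $B_r(y)\subset B_R(y_0)$ \emph{flat}
if $|z-z(y)|\le\delta|z(y)|$ in $B_r(y)$. Let $B_\rho(x)$ be contained in a flat
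ball $B_r(y)$, and let $h$ be the harmonic extension of $z|_{\pa B_\rho(x)}$. The
maximum principle gives $|z-h|\le2\delta|z(y)|\le4\delta|z|$. We take
$\varphi=z-h$ in \eqref{3.harm}:
$$
  \int_{B_\rho(x)}|\na(z-h)|^2dx\le C\delta\rho\,\theta(x,\rho)+C\rho^2.
$$
Now fix $\delta$ such that $C\delta\le\eta$. Then \eqref{3.camp} shows that
\begin{equation}\label{3.flat}
  \theta(x,\rho)\le C(\rho/r)^{2/3}\big(\theta(y,r)+r\big)
  \quad\mbox{for }x\in B_{r/2}(y),\ \rho\le r/2.
\end{equation}
By \eqref{3.small} and flatness, $\theta(y,r)+r\le C\mu|z(y)|^2$. Hence,
Morrey's lemma gives
\begin{equation}\label{3.osc}
  |z(x)-z(y)|\le C_2\sqrt\mu\,|z(y)|\quad\mbox{for }x\in B_{r/2}(y),
\end{equation}
where $C_2$ is independent of $\mu$ and $G$. We decrease $\mu$ such that
$(1+C_2\sqrt\mu)^4\le1+\delta$.

{\em Step 3: Induction on scales.}
The following argument is a variant of Schoen's method for a priori estimates
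\cite{Sch84}. For $r=2^{-i}R$ with $i\ge3$, let $P(r)$ be the statement that
$B_r(y)$ is flat for all $y\in B_{R-4r}(y_0)$. By Step 1, $z$ is uniformly
continuous and bounded away from zero in $B_R(y_0)$. So $P(r)$ is true for large
$i$.

Assume that $P(r)$ holds and $i\ge4$. Let $y\in B_{R-8r}(y_0)$ and
$x\in B_{2r}(y)$. The segment from $y$ to $x$ lies in $B_{R-4r}(y_0)$. We divide
it into four pieces of length less than $r/2$ and apply \eqref{3.osc} to each of
them:
$$
  |z(x)-z(y)|\le\big((1+C_2\sqrt\mu)^4-1\big)|z(y)|\le\delta|z(y)|.
$$
This is $P(2r)$. By induction, $B_{R/8}(y_0)$ is flat, and \eqref{3.flat} proves
the claim for $r\le R/16$. For larger $r$, we have
$\theta(y_0,r)\le16\theta(y_0,R)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop.hol}}

Let $\mu$ be as in Lemma \ref{lem.reg}, let $0<\nu\le\mu/6$, and fix
$y_0\in B_{3/2}$. We call $r\in(0,\frac12]$ \emph{good} if
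$$
  \theta(y_0,r)+(C_1+1)r^{1/2}\le\nu H(y_0,r).
$$
Let $r$ be good and $y\in B_{r/2}(y_0)$. Then $\theta(y,r/2)\le2\nu H(y_0,r)$.
If $\nu$ is small, depending only on $\CC$, \eqref{3.poi} shows that
$H(y,r/2)\ge\frac12H(y_0,r)$. Consequently,
$$
  \theta(y,r/2)-\mu H(y,r/2)\le-\nu H(y_0,r)\le-(C_1+1)(r/2)^{1/2}.
$$
We infer from \eqref{3.W} that, for $\rho\le r/2$,
$$
  \theta(y,\rho)-\mu H(y,\rho)\le-\rho^{2\mu}(r/2)^{1/2-2\mu}\le-\rho^{1/2}.
$$
Thus \eqref{3.small} holds with $R=r/4$, and Lemma \ref{lem.reg} gives
\begin{equation}\label{3.good}
  \theta(y_0,\rho)\le C(\rho/r)^{2/3}\big(\theta(y_0,r)+r\big)
  \quad\mbox{for }\rho\le r,\mbox{ if $r$ is good}.
\end{equation}

Let $r_*$ be the largest good radius, or $r_*=0$ if there is none. For a.e.\
$r\in(r_*,\frac12)$, it follows from \eqref{3.H} that
$r\pa_rH\ge2\nu H-Cr^{1/2}$. We integrate from $r$ to $\frac12$ and use
\eqref{3.bd} to find that $H(y_0,r)\le Cr^{2\nu}$ for $r\ge r_*$. If also
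$r\le\frac14$, an integration of \eqref{3.H} over $(r,2r)$ gives
$$
  \theta(y_0,r)\le C\big(H(y_0,2r)+r^{1/2}\big)\le Cr^{2\nu}.
$$
For $r\in[\frac14,\frac12]$, this bound is contained in \eqref{3.bd}. For
$r<r_*$, it follows from \eqref{3.good} and the bound at $r_*$. Hence
$\theta(y_0,r)\le Cr^{2\nu}$ for all $y_0\in B_{3/2}$ and $r\le\frac12$.
Morrey's lemma and \eqref{3.bd} complete the proof. \qed


\section{Strong convergence of the gradients}\label{sec.conv}

We now turn convergence in $L^2$ into convergence in $H^1_{\rm loc}$. The test
function in Step 2 below is modeled on \cite[Section 4]{BrJu18}: it is the
difference of two solutions, multiplied by a weight that vanishes where the
equation degenerates. Step 1 shows that the weight hides no energy.

\begin{proposition}\label{prop.conv}
There exist $\vartheta\in(0,1)$ and $C>0$, depending only on $\CC$, with the
following property. Let $z$ and $\tilde z$ be minimizers in $B_4$ with forces
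$f$ and $\tilde f$, possibly for different functions $G$. Let $K$ be the sum of
the $L^2(B_4)$ norms of $z$, $\tilde z$, $f$, and $\tilde f$. Then
$$
  \|\na(z-\tilde z)\|_{L^2(B_{1/2})}
  \le CK^{1-\vartheta}\|z-\tilde z\|_{L^2(B_1)}^\vartheta.
$$
\end{proposition}

\begin{proof}
We may assume that $K=1$. Proposition \ref{prop.hol} bounds $z$ and $\tilde z$
in $C^\nu(\overline{B_1})\cap H^1(B_1)$. By interpolation,
$$
  \eps:=\|z-\tilde z\|_{L^\infty(B_1)}
  \le C\|z-\tilde z\|_{L^2(B_1)}^{2\nu/(2\nu+3)}.
$$
So it suffices to show that
$\|\na(z-\tilde z)\|_{L^2(B_{1/2})}^2\le C\sqrt\eps$, and we may suppose that
$0<\eps\le\frac14$. Set $\delta=\sqrt\eps\ge2\eps$, and choose
$\phi\in C_c^\infty(B_1)$ with $0\le\phi\le1$ and $\phi=1$ in $B_{1/2}$.

{\em Step 1: The energy near the vertex.}
We use $\chi=\phi\min\{1,3\delta/|z|\}$ in \eqref{3.rad}:
\begin{align*}
  \int_{\{|z|<3\delta\}}\phi|\na z|^2dx
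  &+\int_{\{|z|\ge3\delta\}}\frac{3\delta\phi}{|z|}
  \big(|\na z|^2-|\na|z||^2\big)dx\\
  &\le3\delta\int_{B_1}\big(|\na z||\na\phi|+|f|\big)dx\le C\delta.
\end{align*}
The second integral is nonnegative, so the first one is at most $C\delta$. The
same holds for $\tilde z$. Since $|z|<2\delta$ implies $|\tilde z|<3\delta$, we
obtain
\begin{equation}\label{4.near}
  \int_{\{|z|<2\delta\}}\phi|\na(z-\tilde z)|^2dx\le C\delta.
\end{equation}

{\em Step 2: The weighted difference.}
Define the weight $\omega=\min\{1,(|z|/\delta-1)_+\}$. It belongs to $H^1$, and
$|\na\omega|\le|\na z|/\delta$. On the support of $\phi\omega$, we have
$|z|\ge\delta$ and $|\tilde z|\ge\delta/2$. Therefore,
$\varphi=\phi\omega(z-\tilde z)$ is admissible in \eqref{3.harm} for both maps.
As $|\varphi|\le\eps$, this leads to
\begin{align*}
  \int\phi\omega|\na(z-\tilde z)|^2dx
  &\le\eps\int_{B_1}|\na(z-\tilde z)||\na(\phi\omega)|dx\\
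  &\phantom{xx}{}+\eps\int_{B_1}\Big(\frac{C}{\delta}
  \big(|\na z|^2+|\na\tilde z|^2\big)+|f|+|\tilde f|\Big)dx
  \le\frac{C\eps}{\delta}=C\delta.
\end{align*}
We have $\omega=1$ on $\{|z|\ge2\delta\}$. Adding \eqref{4.near} finishes the
proof.
\end{proof}


\section{Existence of solutions to the flow model}\label{sec.ex}

Let $\CC$ again be the cone of Section \ref{sec.ref}. We denote by $L^2_\sigma$
the closure in $L^2(\Omega)$ of the smooth divergence-free fields with compact
support. The force $F$ and the stress $\sigma$ are defined by Lemma
\ref{lem.diss}(iii).

\begin{theorem}[Global weak solutions]\label{thm.ex}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, let $\kappa>0$, and
assume {\rm(H1)--(H3)}. Let $v^0\in L^2_\sigma$ and $z^0\in H^1(\Omega;\CC)$
satisfy $\EE(v^0,z^0)<\infty$. Then \eqref{1.v}--\eqref{1.bc} has a weak
solution $(v,z)$ in the following sense. We have $z\in\CC$ and $s\in J$ a.e.,
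$z(0)=z^0$, and
\begin{align*}
  &v\in L^\infty(0,\infty;L^2_\sigma)\cap L^2(0,\infty;H_0^1(\Omega)),\quad
  z-z^0\in L^\infty(0,\infty;H^1_0(\Omega)),\\
  &\pa_tz\in L^2(0,T;L^{3/2}(\Omega)),\quad
  \mathring z\in L^2(0,\infty;L^2(\Omega)),\quad\psi'(s)\in L^2(0,T;L^2(U))
\end{align*}
for all $T>0$ and $U\Subset\Omega$. For all divergence-free
$w\in C_c^\infty([0,\infty)\times\Omega)$,
\begin{equation}\label{ex.v}
  \int_0^\infty\!\!\int_\Omega\Big(-v\cdot\pa_tw
  +\big(\sigma-v\otimes v-\na z^\top\na z\big):\na w\Big)dxdt
  =\int_\Omega v^0\cdot w(0)dx.
\end{equation}
For a.e.\ $t>0$, all $\phi\in C_c^\infty(\Omega)$, and all skew matrix fields
$S\in C_c^\infty(\Omega)$,
\begin{equation}\label{ex.z}
  \int_\Omega\big(\na z:\na X+(F+\na\Psi(z))\cdot X\big)dx=0,\quad
  \mbox{where }X=\phi z+S\star z.
\end{equation}
Moreover, for a.e.\ $t>0$, identity \eqref{3.inn} holds with $f=F+\na\Psi(z)$,
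and
\begin{equation}\label{ex.E}
  \EE(v(t),z(t))+\int_0^t\!\!\int_\Omega\DD(z;\mathring z,Dv)dxdt'
  \le\EE(v^0,z^0).
\end{equation}
Finally, $z\in L^2(0,T;C^\nu(\overline U))$ for all $T>0$ and $U\Subset\Omega$,
with $\nu$ from Proposition \ref{prop.hol}.
\end{theorem}

\begin{remark}[Comments]\rm
1.\ By \eqref{2.F}, identity \eqref{ex.z} with $\phi=0$ is the weak form of
\eqref{1.n}. With $S=0$, it is \eqref{1.s} tested with $s\phi$. This is the
renormalization used in \cite{BrJu18}. It is natural already in the static case,
where $s$ may have a kink at a plane defect \cite{AmVi91}. For a.e.\ $t$, the
set $\{s(t)\neq0\}$ is open by the H\"older continuity. In this set we may
replace $\phi$ by $\phi/s$, so \eqref{1.s} holds there without the weight.

2.\ For even $\ell$, the data may contain disclinations of half-integer
strength. The choice $\kappa=1/3$ gives
$|\na z|^2=\frac12|\na Q|^2$, which is the one-constant Landau--de Gennes energy
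restricted to uniaxial tensors.

3.\ Our proof does not cover unequal Frank constants, because Lemma
\ref{lem.mono} relies on the isotropy of the elastic energy. We make no claim
about uniqueness or about regularity at the boundary.
\qed
\end{remark}

\subsection{Solution of a time-discrete problem}

The approximation depends on one index $j\in\N$. It has three ingredients.

First, we choose increasing finite-dimensional spaces $Y_j$ of smooth
divergence-free fields with compact support. By separability, we can arrange
that every such field is a $C^1$ limit of elements of $\bigcup_jY_j$ whose
supports lie in a fixed compact subset of $\Omega$.

Second, we set $\na_jz=\varrho_j*(1_\Omega\na z)$, where $\varrho_j$ is a
standard mollifier of radius $1/j$. Then
\begin{equation}\label{ex.moll}
  \|\na_jz\|_{L^2}\le\|\na z\|_{L^2},\qquad
  \|\na_jz\|_{L^2}\le Cj\|z\|_{L^2}\ \mbox{ if }z\in H_0^1(\Omega).
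\end{equation}

Third, we exhaust $J$ by increasing intervals $[a_j,b_j]$. We require that
$a_1<0<b_1$, that $\psi'(a_1)<0<\psi'(b_1)$, and that $\psi$ is convex on
$(-\frac12,a_1]$ and on $[b_1,1)$. Let $\psi_j\in C^1(\R)$ be equal to $\psi$ on
$[a_j,b_j]$ and affine on both sides of this interval. Then
$0\le\psi_j\uparrow\psi$ on $\R$. The function $p_j=\psi_j'-\psi_1'$ is bounded,
Lipschitz, and nondecreasing, and it vanishes near zero. We write
$\Psi_j(z)=\psi_j(s)$ and
$$
  E_j(z)=\int_\Omega\Big(\frac12|\na z|^2+\psi_j(s)\Big)dx,\qquad
  {\mathcal A}=\{z\in H^1(\Omega;\CC):z-z^0\in H_0^1(\Omega)\}.
$$

The next lemma is a discrete substitute for De Giorgi's variational
interpolation \cite[Chapter 3]{AGS05}. A direct comparison with $\hat z$ would
give only $\frac12\|q\|_*^2$ on the left-hand side of \eqref{ex.step}.

\begin{lemma}[Choice of the time step]\label{lem.step}
Let $\hat z\in{\mathcal A}$ and $0<\eps\le1$. Let $\|\cdot\|_*$ be a Hilbert
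norm equivalent to the $L^2$ norm, and let ${\mathcal L}$ be a linear functional
with $E_j(\hat z)+\frac12\|{\mathcal L}\|_*^2\le C_*$. Then there exist
$\tau\in[\tau_0,\eps]$, where $\tau_0>0$ depends only on $\eps$ and $C_*$, and a
minimizer $z\in{\mathcal A}$ of
\begin{equation}\label{ex.min}
  E_j(z)+{\mathcal L}(z-\hat z)+\frac1{2\tau}\|z-\hat z\|_*^2
\end{equation}
such that $q=(z-\hat z)/\tau$ satisfies
\begin{equation}\label{ex.step}
  E_j(z)+\tau\big(\|q\|_*^2+{\mathcal L}(q)\big)
  \le E_j(\hat z)+\eps\tau\Big(\frac12\|q\|_*^2+2\Big).
\end{equation}
\end{lemma}

\begin{proof}
Since $\CC$ is closed, the direct method provides a minimizer for each $\tau>0$.
Let $\Phi(\tau)$ be the minimum, and set
$g(\tau)=(E_j(\hat z)-\Phi(\tau))/\tau$. Then $g\ge0$ and
$g(\eps)\le C_*/\eps$. Consider the values $\tau=\eps(1+\eps)^{-i}$ for
$1\le i\le C_*\eps^{-3}+1$. At least one of them satisfies
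$$
  g((1+\eps)\tau)\le g(\tau)+\eps^2,
$$
since otherwise summation would give $g(\eps)>C_*/\eps$. Let $z$ be a minimizer
for this $\tau$. Using $z$ as a competitor for the step $(1+\eps)\tau$, we find
that
$$
  (1+\eps)g((1+\eps)\tau)\ge g(\tau)+\frac{\eps}{2(1+\eps)}\|q\|_*^2.
$$
The last two inequalities imply that
$g(\tau)\ge\frac12(1-\eps)\|q\|_*^2-2\eps$. This is \eqref{ex.step}, because
$\tau g(\tau)=E_j(\hat z)-E_j(z)-\tau{\mathcal L}(q)-\frac\tau2\|q\|_*^2$.
\end{proof}

We now define the scheme for fixed $j\ge2$. It starts from $z^0$ and the $L^2$
projection of $v^0$ onto $Y_j$. Let
$(\hat v,\hat z)=(v^{k-1},z^{k-1})\in Y_j\times{\mathcal A}$ be given. For
$q\in L^2(\Omega;\R^m)$ and $w\in Y_j$, set
$$
  {\mathcal T}w=w\cdot\na_j\hat z-Sw\star\hat z,\qquad
  \QQ(q,w)=\int_\Omega\DD(\hat z;q+{\mathcal T}w,Dw)dx.
$$
This is a nonnegative quadratic form in $(q,w)$. We denote the associated
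symmetric bilinear form by $\QQ[\cdot,\cdot]$. We apply Lemma \ref{lem.step}
with
$$
  \|q\|_*^2=\QQ(q,0),\qquad{\mathcal L}(q)=\QQ[(0,\hat v),(q,0)],
$$
and a parameter $\eps=\eps_j$ that is fixed below. This defines $\tau_k$, $z^k$,
and $q^k=(z^k-\hat z)/\tau_k$. Then $v^k\in Y_j$ is given by the explicit step
\begin{equation}\label{ex.vk}
  \int_\Omega\bigg(\frac{v^k-\hat v}{\tau_k}+\hat v\cdot\na\hat v\bigg)\cdot w\,dx
  +\QQ[(q^k,\hat v),(0,w)]=0\quad\mbox{for all }w\in Y_j.
\end{equation}
We abbreviate $t_k=\tau_1+\cdots+\tau_k$ and
$$
  \mathring z^k=q^k+{\mathcal T}\hat v,\quad
  F^k=\sM(\hat z)\mathring z^k+\sB(\hat z)^*D\hat v,\quad
  \QQ^k=\QQ(q^k,\hat v),\quad\EE^k=\frac12\|v^k\|_{L^2}^2+E_j(z^k).
$$
In view of \eqref{ex.min}, $z^k$ is a minimizer in the sense of Section
\ref{sec.hol} with force
\begin{equation}\label{ex.fk}
  f^k=F^k+\na\Psi_j(z^k).
\end{equation}

\subsection{Uniform estimates}

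Set $\EE_0=\EE(v^0,z^0)$.

\begin{lemma}[Discrete energy inequality]\label{lem.en}
The parameter $\eps_j\le j^{-2}$ can be chosen such that the scheme reaches the
time $j$ in finitely many steps and, for all $k$ with $t_{k-1}<j$,
\begin{align}
  &\EE^k+(1-j^{-2})\sum_{i=1}^k\tau_i\QQ^i\le\EE_0+j^{-2}t_k, \label{ex.en}\\
  &\|z^k-z^{k-1}\|_{L^2}^2+\|v^k-v^{k-1}\|_{L^2}^2\le j^{-4}(1+\QQ^k).
  \label{ex.inc}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $\EE^{k-1}\le\EE_0+1$. We denote by $C_j\ge1$ constants that depend
on $j$ and the data but not on $k$ or $\eps$. All norms on $Y_j$ are equivalent,
and $\hat z$ is bounded in $H^1(\Omega)$. Hence
$\|{\mathcal T}w\|_{L^2}\le C_j\|w\|_{L^2}$ and $\|{\mathcal L}\|_*\le C_j$. In
particular, $\tau_k$ has a positive lower bound independent of $k$. Lemma
\ref{lem.diss}(ii) and \eqref{ex.vk} give
\begin{equation}\label{ex.aux}
  \|q^k\|_{L^2}^2+\|q^k\|_*^2+\tau_k^{-2}\|v^k-\hat v\|_{L^2}^2
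  \le C_j(1+\QQ^k).
\end{equation}
Observe that $\|q^k\|_*^2+{\mathcal L}(q^k)=\QQ[(q^k,\hat v),(q^k,0)]$. We take
$w=\tau_k\hat v$ in \eqref{ex.vk} and add \eqref{ex.step}. The convective term
vanishes, and the two bilinear terms add up to $\tau_k\QQ^k$:
\begin{align*}
  \EE^k+\tau_k\QQ^k
  &\le\EE^{k-1}+\eps\tau_k\Big(\frac12\|q^k\|_*^2+2\Big)
  +\frac12\|v^k-\hat v\|_{L^2}^2\\
  &\le\EE^{k-1}+C_j\eps\tau_k(1+\QQ^k).
\end{align*}
We fix $\eps_j=1/(C_jj^2)$ with the largest of these constants. Since
$j^{-2}t_k\le j^{-2}(j+1)\le1$, the bound $\EE^k\le\EE_0+1$ and \eqref{ex.en}
follow by induction. Estimate \eqref{ex.inc} follows from \eqref{ex.aux} and
$\tau_k\le\eps_j$.
\end{proof}

\begin{lemma}[Estimate for the potential]\label{lem.pot}
For every $U\Subset\Omega$, there exists $C_U$, independent of $j$ and $k$, such
that $\|\psi_j'(s^k)\|_{L^2(U)}\le C_U(1+\|F^k\|_{L^2(\Omega)})$.
\end{lemma}

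\begin{proof}
We omit the index $k$. Let $\phi\in C_c^\infty(\Omega)$ equal one in $U$. We use
$\chi=\phi^2p_j(s)/s$ in \eqref{3.rad}. Since $|z|^2=\kappa s^2$,
\begin{align*}
  \na z:\na(\chi z)
  &=\phi^2\frac{p_j}{s}\big(|\na z|^2-\kappa|\na s|^2\big)
  +\kappa\phi^2p_j'|\na s|^2+2\kappa\phi p_j\na s\cdot\na\phi,\\
  \chi f\cdot z&=\phi^2p_j\Big(p_j+\psi_1'(s)+F\cdot\frac zs\Big).
\end{align*}
The first two terms in the first line are nonnegative, and $\psi_1'$ is bounded.
Therefore, $\|\phi p_j(s)\|_{L^2}\le C_U(1+\|F\|_{L^2}+\|\na s\|_{L^2})$, and
\eqref{ex.en} bounds the last norm.
\end{proof}

On $(t_{k-1},t_k]$, we define the piecewise constant functions
$$
  (\bar v_j,\bar z_j)=(v^k,z^k),\quad(\hat v_j,\hat z_j)=(v^{k-1},z^{k-1}),\quad
  (\mathring z_j,F_j,f_j)=(\mathring z^k,F^k,f^k).
$$
Let $v_j$ and $z_j$ be the piecewise affine interpolants. Fix $T>0$ and let
$j>T$. Lemmas \ref{lem.diss}, \ref{lem.en}, \ref{lem.pot} and Korn's inequality
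provide the following bounds, uniformly in $j$:
\begin{equation}\label{ex.bds}
\begin{aligned}
  &v_j,\ \hat v_j\ \mbox{ in }L^\infty(0,T;L^2(\Omega)),
  &&\hat v_j\ \mbox{ in }L^2(0,T;H^1_0(\Omega)),\\
  &z_j,\ \bar z_j,\ \hat z_j\ \mbox{ in }L^\infty(0,T;H^1(\Omega)),
  &&\mathring z_j,\ F_j\ \mbox{ in }L^2(0,T;L^2(\Omega)),
\end{aligned}
\end{equation}
and $\psi_j'(\bar s_j)$, $f_j$ are bounded in $L^2(0,T;L^2(U))$ for
$U\Subset\Omega$. By the embedding $H^1\subset L^6$,
\begin{equation}\label{ex.dt}
  \pa_tz_j=\mathring z_j-\hat v_j\cdot\na_j\hat z_j+S\hat v_j\star\hat z_j
\end{equation}
is bounded in $L^2(0,T;L^{3/2}(\Omega))$. Finally, \eqref{ex.inc} and
\eqref{ex.moll} show that
\begin{equation}\label{ex.diff}
  \bar v_j-\hat v_j,\quad\bar z_j-\hat z_j,\quad\na_j(\bar z_j-\hat z_j)\ \to0
  \quad\mbox{in }L^2(0,T;L^2(\Omega)).
\end{equation}

\subsection{The limit $j\to\infty$}

We pass to subsequences without changing the notation. A diagonal argument makes
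them independent of $T$.

{\em Step 1: Convergence in $L^2$.}
By \eqref{ex.bds}, \eqref{ex.dt}, and the Aubin--Lions lemma \cite{Sim87},
$z_j\to z$ in $C([0,T];L^2(\Omega))$. In view of \eqref{ex.diff}, $\bar z_j$ and
$\hat z_j$ converge to $z$ in $L^2$ and a.e. Hence $z\in\CC$ a.e., $z(0)=z^0$,
and $z(t)-z^0\in H_0^1(\Omega)$.

For $w\in Y_i$ and $j\ge i$, equation \eqref{ex.vk} reads as
\begin{align}
  \frac{d}{dt}\int_\Omega v_j\cdot w\,dx
  &=\int_\Omega\Big(\hat v_j\otimes\hat v_j:\na w
  -\big(\sB(\hat z_j)\mathring z_j+\sV(\hat z_j)D\hat v_j\big):Dw\Big)dx
  \label{ex.vj}\\
  &\phantom{xx}{}
  -\int_\Omega F_j\cdot\big(w\cdot\na_j\hat z_j-Sw\star\hat z_j\big)dx.\nonumber
\end{align}
For fixed $w$, the right-hand side is bounded in $L^2(0,T)$. By the
Arzel\`a--Ascoli theorem, $v_j(t)\rightharpoonup v(t)$ weakly in $L^2_\sigma$,
uniformly in $t\le T$. Together with \eqref{ex.diff}, the $L^2(0,T;H^1_0)$ bound,
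and Rellich's theorem, this implies that $\hat v_j\to v$ strongly in
$L^2(0,T;L^2(\Omega))$ and weakly in $L^2(0,T;H_0^1(\Omega))$.

{\em Step 2: Convergence of the gradients.}
For every $t$, the map $\bar z_j(t)$ is a minimizer with force $f_j(t)$. Let $B$
be a ball such that the concentric ball $8B$ is compactly contained in $\Omega$.
The functions
$$
  K_j(t)=\|\bar z_j(t)\|_{L^2(8B)}+\|f_j(t)\|_{L^2(8B)}
$$
are bounded in $L^2(0,T)$. We apply Proposition \ref{prop.conv}, after
rescaling, to $\bar z_i(t)$ and $\bar z_j(t)$. H\"older's inequality in time
gives
$$
  \|\na(\bar z_i-\bar z_j)\|_{L^2((0,T)\times B)}
  \le C_B\|K_i+K_j\|_{L^2(0,T)}^{1-\vartheta}
  \|\bar z_i-\bar z_j\|_{L^2((0,T)\times\Omega)}^\vartheta\to0
$$
as $i,j\to\infty$. Taking into account \eqref{ex.diff}, we conclude that
\begin{equation}\label{ex.strong}
  \na\bar z_j\to\na z,\quad\na_j\hat z_j\to\na z\quad
  \mbox{strongly in }L^2(0,T;L^2(U)),\ U\Subset\Omega.
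\end{equation}
Similarly, Proposition \ref{prop.hol} and Fatou's lemma show that
$z\in L^2(0,T;C^\nu(\overline U))$.

{\em Step 3: Identification of the forces.}
We can now pass to the limit in \eqref{ex.dt} and obtain
$\mathring z_j\rightharpoonup\mathring z$ weakly in $L^2$. Lemma
\ref{lem.diss}(i) and dominated convergence give
$$
  \sB(\hat z_j)\mathring z_j+\sV(\hat z_j)D\hat v_j\rightharpoonup
  \sB(z)\mathring z+\sV(z)Dv\quad\mbox{weakly in }L^2.
$$
This holds also on the defect set, since $\sB$ and $\sV$ are continuous at the
vertex. The weak limit of $F_j$ equals $F$ on $\{z\neq0\}$. It may differ from
$F$ on $\{z=0\}$. This is harmless, because in the limit it is only multiplied
by $z$, $S\star z$, or $\na z$, and these vanish a.e.\ on $\{z=0\}$.

Since $\psi_j\ge\psi_i$ for $j\ge i$, Fatou's lemma and monotone convergence
yield
\begin{equation}\label{ex.psi}
  \int_\Omega\psi(s(t))dx\le\liminf_{j\to\infty}\int_\Omega\psi_j(\bar s_j(t))dx
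  <\infty\quad\mbox{for a.e.\ }t.
\end{equation}
Thus $s\in J$ a.e. It follows that $\psi_j'(\bar s_j)\to\psi'(s)$ a.e.\ and
weakly in $L^2(0,T;L^2(U))$.

{\em Step 4: The equations.}
The map $\bar z_j(t)$ satisfies \eqref{3.rad} and \eqref{3.inn} with force
$f_j(t)$. Rotating it by $\exp(t'S(x))$ and differentiating at $t'=0$, we see
that it also satisfies the Euler--Lagrange equation for the variation
$S\star\bar z_j$. We multiply these identities by a smooth function of $t$ and
integrate. Every term is either quadratic in $(\bar z_j,\na\bar z_j)$, or the
product of $f_j$ with a linear function of $(\bar z_j,\na\bar z_j)$. Hence
\eqref{ex.strong} and Step 3 allow us to pass to the limit. Using a countable
dense set of test functions, we obtain \eqref{ex.z} and \eqref{3.inn} for a.e.\
$t$.

If $\diver w=0$, then $\int_\Omega w\cdot\na\psi_j(\bar s_j)dx=0$. So
\eqref{3.inn} for $\bar z_j$ becomes
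$$
  \int_\Omega F_j\cdot(w\cdot\na\bar z_j)dx
  =-\int_\Omega\na\bar z_j^\top\na\bar z_j:\na w\,dx.
$$
By \eqref{ex.strong}, the integral $\int_\Omega F_j\cdot(w\cdot\na_j\hat z_j)dx$
therefore converges to $-\int_\Omega\na z^\top\na z:\na w\,dx$ in the sense of
distributions in $t$. By Steps 1 and 3 and \eqref{2.sigma}, the remaining terms
on the right-hand side of \eqref{ex.vj} converge to
$\int_\Omega(v\otimes v-\sigma):\na w\,dx$. This proves \eqref{ex.v} for
products of a function of $t$ and a field in $\bigcup_iY_i$. The general case
follows by density.

\subsection{Energy inequality}

Let $\DD[\xi;\cdot,\cdot]$ be the bilinear form associated with
$\DD(\xi;\cdot)$. Set $u_j=(\mathring z_j,D\hat v_j)$ and $u=(\mathring z,Dv)$.
By Lemma \ref{lem.diss}(ii),
$$
  \DD(\hat z_j;u_j)\ge2\DD[\hat z_j;u_j,u]-\DD(\hat z_j;u).
$$
Since $z$ is a Sobolev function of $(t,x)$, we have $\mathring z=0$ a.e.\ on
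$\{z=0\}$. Hence $\sM(\hat z_j)\mathring z\to\sM(z)\mathring z$ strongly in
$L^2$, although $\sM$ is discontinuous at the vertex. The terms with $\sB$ and
$\sV$ converge in the same way. As $u_j\rightharpoonup u$ weakly in $L^2$, we
infer that
$$
  \liminf_{j\to\infty}\int_0^t\!\!\int_\Omega\DD(\hat z_j;u_j)dxdt'
  \ge\int_0^t\!\!\int_\Omega\DD(z;\mathring z,Dv)dxdt'.
$$
For a.e.\ $t$, we have $\bar v_j(t)\to v(t)$ in $L^2(\Omega)$ and
$\bar z_j(t)\rightharpoonup z(t)$ in $H^1(\Omega)$. Thus \eqref{ex.en} and
\eqref{ex.psi} imply \eqref{ex.E}. The bounds on $(0,\infty)$ follow from
\eqref{ex.E} and Lemma \ref{lem.diss}(ii). Theorem \ref{thm.ex} is proved. \qed


\begin{appendix}
\section{Calculation of the viscous stress}

We prove Lemma \ref{lem.diss}. Let $L$ be a linear map from $\R^m$ to the
symmetric matrices with $L(se(n))=s\,n\otimes n$. For $z=se(n)\ne0$, we
decompose $q\in\R^m$ as $q=ae(n)+de(n)b+q^\perp$, where $q^\perp$ is normal to
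$\CC$. With a constant $\Lambda>0$, we define
\begin{align*}
  \sM(z)q\cdot q&=\beta_2a^2+g_1|b|^2+\Lambda|q^\perp|^2,\\
  \sB(z)q&=\beta_1a\,n\otimes n+\tfrac12g_2(b\otimes n+n\otimes b)
  +\beta_1(0)Lq^\perp,\\
  \sV(z)A:A&=\alpha_1(n\cdot An)^2+\alpha_4|A|^2+(\alpha_5+\alpha_6)|An|^2.
\end{align*}
These expressions are invariant under $(n,b)\mapsto(-n,-b)$, so they are also
well defined for even $\ell$. At the vertex, we set $\sM(0)=\Lambda{\mathbb I}$,
$\sB(0)=\beta_1(0)L$, and $\sV(0)=\alpha_4(0){\mathbb I}$.

Since $L(q-q^\perp)=a\,n\otimes n+b\otimes n+n\otimes b$, we have
$$
  (\sB(z)-\sB(0))q=\big(\beta_1(s)-\beta_1(0)\big)a\,n\otimes n
  +\Big(\frac{g_2(s)}2-\beta_1(0)\Big)(b\otimes n+n\otimes b).
$$
So (i) follows from (H2). Statement (ii) follows from (H3) and Young's
inequality if $\Lambda$ is large. At the vertex, we use that $\alpha_4(0)>0$ by
(H2)--(H3).

It remains to check (iii). Let $z\ne0$, and let $q'$ be a tangent vector with
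coordinates $(a',b')$. As $\mathring z$ has the coordinates $(\dot s,sN)$,
$$
  F\cdot q'=(\beta_2\dot s+\beta_1n\cdot An)a'+(g_1sN+g_2An)\cdot b'.
$$
The choices $(a',b')=(s,0)$ and $(0,s\,Sn)$ give \eqref{2.F}. Next, we split
$\na w=Dw+Sw$ in \eqref{1.sigma} and use (H2):
\begin{align*}
  \sigma:Dw&=(\beta_1\dot s+\alpha_1n\cdot An)\,n\cdot(Dw)n
  +\big(\gamma_2N+(\alpha_5+\alpha_6)An\big)\cdot(Dw)n+\alpha_4A:Dw,\\
  \sigma:Sw&=-(\gamma_1N+\gamma_2An)\cdot(Sw)n.
\end{align*}
The first line equals $(\sB(z)\mathring z+\sV(z)A):Dw$, and the second line
equals $-F\cdot(Sw\star z)$. On $\{z=0\}$, we have $\mathring z=0$ a.e. There,
both sides of \eqref{2.F} vanish, and both sides of \eqref{2.sigma} reduce to
$\alpha_4(0)A:Dw$. \qed
\end{appendix}


\end{document}
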